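# The probability that a random section defines a symplectic submanifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shiffman and Zelditch asked whether Donaldson's symplectic submanifolds can be obtained by the probabilistic method. We show that they can, and we compute the probability. In dimension $2m\ge4$, the zero set of a random almost holomorphic section of $L^N$ is symplectic with probability $\exp(-(\Lambda+o(1))N^{m-2})$. Here $\Lambda$ is the integral of an explicit function of the Nijenhuis tensor, homogeneous of degree four. In dimension four the probability therefore has a positive limit, and the failure of the adjunction formula is asymptotically Poisson. We also find the sharp probability of $\eta$-transversality for small $\eta$, and give a short probabilistic proof of uniform transversality for jets of several sections.

## 1. Introduction

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2m$, with a compatible almost complex structure $J$ and metric $g=\omega(\cdot,J\cdot)$. Let $L$ be a Hermitian line bundle with a unitary connection $\nabla=\partial+\bar\partial$ of curvature $-2i\omega$.

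### Previous results

Donaldson [D1] proved that for large $N$ some section $s$ of $L^N$ satisfies
$$|\bar\partial s|<|\partial s|\quad\text{on }Z(s)=\{s=0\}.\tag{1.1}$$
Then $Z(s)$ is a symplectic submanifold. His construction perturbs a section step by step on separated families of balls of radius about $N^{-1/2}$. It was extended to several sections and to jets in [A1, D2, A2], and simplified in [A3, Mo]. Shiffman and Zelditch [SZ1] adapted it to linear spaces of almost holomorphic sections.

In [SZ2], Shiffman and Zelditch asked whether such existence theorems can be proved by the probabilistic method. They noted that (1.1) holds on one small ball with probability at least $1-C_\varepsilon N^{-1+\varepsilon}$, and that this cannot be summed over roughly $N^m$ balls. To my knowledge, no global probability estimate has been proved since. Gayet [G, Remark 2.1] points to the same obstacle: random zero sets are not known to be symplectic.

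### Setting

The spaces used in [SZ1, SZ2] depend on auxiliary choices. We use the canonical spaces of Guillemin and Uribe [GU]; Remark 6.1 discusses other choices. The operator $\Delta_N=\nabla^*\nabla-2mN$ on sections of $L^N$ has spectrum in $[-C,C]\cup[4N-C,\infty)$ [GU, MM1]. Let $\mathcal H_N$ be the sum of the eigenspaces with eigenvalue in $[-C,C]$. If $J$ is integrable and $N$ is large, then $\mathcal H_N=H^0(M,L^N)$.

Put $g_N=Ng$. Our random section is
$$s=\pi^{m/2}\sum_j c_jS_j,$$
where $(S_j)$ is an orthonormal basis of $\mathcal H_N$ for the volume of $g_N$, and the $c_j$ are independent standard complex Gaussians. Then $\mathbb E|s(x)|^2\to1$. The law of $Z(s)$ is the same as under Haar measure on the unit sphere of $\mathcal H_N$.

Let $e_1,\dots,e_m$ be a local frame of $T^{1,0}M$ with $g(e_j,\bar e_k)=\frac12\delta_{jk}$. We normalize the Nijenhuis tensor $\nu$ by
$$[\bar e_i,\bar e_j]^{1,0}=\sum_k\nu_{ij}^ke_k,\qquad |\nu|^2=\sum_{i,j,k}|\nu_{ij}^k|^2 .$$
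Skew-symmetry of the bracket and $d\omega=0$ give
$$\nu_{ij}^k=-\nu_{ji}^k,\qquad \nu_{ij}^k+\nu_{jk}^i+\nu_{ki}^j=0.\tag{1.2}$$
For a complex symmetric $m\times m$ matrix $H$, define $b\in\mathbb C^m$ and $f:\mathbb C^m\to\mathbb C$ by
$$b_j=\frac13\sum_{k,l}\nu_{jl}^kH_{lk},\qquad f(z)=\frac12z^THz+b^T\bar z.\tag{1.3}$$
Now let the entries $H_{jk}$, $j\le k$, be independent centred complex Gaussians with $\mathbb E|H_{jk}|^2=1+\delta_{jk}$, and put
$$\Phi(\nu)=\pi^{-m-1}\,\mathbb E\Big[\,|\det H|^2\cdot\operatorname{area}f\big(\{z:|Hz|\le|b|\}\big)\Big].\tag{1.4}$$

### New results

We say that $Z(s)$ is *symplectic* if $s$ vanishes transversally and $\omega$ is nondegenerate on $Z(s)$.

**Theorem A.** *Let $m\ge2$. Then*
$$\lim_{N\to\infty}N^{2-m}\log\mathbb P\big(Z(s)\text{ is symplectic}\big)=-\int_M\Phi(\nu)\,dV_g .$$
*The same limit holds for the probability of (1.1). There are positive constants with $c_m|\nu|^4\le\Phi(\nu)\le C_m|\nu|^4$. For $m=2$ there is a universal constant $c>0$ such that*
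$$\mathbb P\big(Z(s)\text{ is symplectic}\big)\longrightarrow\exp\Big(-c\int_M|\nu|^4\,dV_g\Big).$$

So in dimension four a positive proportion of all sections define symplectic surfaces. In higher dimensions the proportion is positive but exponentially small, unless $J$ is integrable.

Almost surely $s$ vanishes transversally, by Sard's theorem, and $\nabla s$ orients $Z(s)$. For $m=2$, call a point of $Z(s)$ *anticomplex* if its tangent plane is a complex line with the opposite of the complex orientation.

**Theorem B.** *Let $m=2$. The anticomplex points of $Z(s)$ converge in law to a Poisson process on $M$ with intensity*
$$\frac{25}{162\pi^2}\,|\nu|^4\,dV_g .$$
*If $X_N$ is their number, then with probability tending to one*
$$\chi(Z(s))=N\,c_1(M)c_1(L)-N^2c_1(L)^2-2X_N .$$

From now on, distances, volumes and derivatives are measured in $g_N$ unless stated otherwise. Put $t=N^{-1/2}$, $\nabla_j=\nabla_{te_j}$ and $\nabla_{\bar j}=\nabla_{t\bar e_j}$. We identify $\partial s$ and $\bar\partial s$ with the vectors $(\nabla_js)$ and $(\nabla_{\bar j}s)$. A section is *$\eta$-transverse* if $\max(|s|,|\partial s|)>\eta$ everywhere.

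**Theorem C.** *Let $m\ge1$ and fix $c>0$. As $\eta\to0$, uniformly in $N\ge\eta^{-c}$,*
$$\log\mathbb P(s\text{ is }\eta\text{-transverse})=-(m+1+o(1))\,c_1(L)^mN^m\eta^2 .$$

This covers Donaldson's regime, where $\eta$ is small and fixed and $N\to\infty$. It also shows that $(m+1)c_1(L)^mN^m\min_M\max(|s|,|\partial s|)^2$ converges in law to a standard exponential variable.

For an $r$-tuple of sections, let $j^ks(x)$ consist of the $(l,0)$-parts of the symmetrized derivatives $\nabla^ls(x)$, $l\le k$. In a frame, it lies in the space $P$ of polynomial maps $\mathbb C^m\to\mathbb C^r$ of degree at most $k$.

**Theorem D.** *Let $\Sigma\subset P$ be closed and invariant under $U(m)$ and $\mathbb C^*$. Suppose that the $\eta$-neighbourhood of $\{p\in\Sigma:|p|\le1\}$ has volume $O(\eta^{2m+\delta})$ for some $\delta\in(0,1]$. For each sufficiently small $\eta$ and all large $N$, an $r$-tuple of independent random sections satisfies*
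$$\operatorname{dist}(j^ks,\Sigma)\ge\eta,\qquad|\nabla^ls|\le\eta^{-1},\qquad|\nabla^l\bar\partial s|\le\eta^{-1}N^{-1/2}\qquad(l\le k+2)$$
*everywhere on $M$, with probability at least $\exp(-\eta^{\delta/2}N^m)$.*

For example, take $k=1$, $r\le m$ and $\Sigma=\{s=0,\ \operatorname{rank}\partial s<r\}$, which has complex codimension $m+1$. This gives the symplectic submanifolds of Donaldson and Auroux. Their existence is of course known. What is new in Theorem D is the probability bound and the proof, which uses neither Donaldson's iteration nor any algebraic structure on $\Sigma$.

### Method

The derivative $\bar\partial s$ has size $t$. So (1.1) typically fails only within distance $O(t)$ of a zero of $\partial s$ at which $s=O(t^2)$. Such points have density of order $t^4=N^{-2}$, and the volume is of order $N^m$. This explains the exponent $m-2$.

Section 2 finds the leading term of $\bar\partial s$. Section 3 passes from local to global probabilities, using a multiscale application of the Lovász local lemma [EL]. Sections 4 and 5 compute the local probabilities.

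Several ingredients have precedents. Truncation of white noise is standard in Gaussian percolation; see [MV]. The volume argument used for small probabilities is a quantitative Bulinskaya lemma, as in [NS]. A quadratic Nijenhuis correction to the symbol of $\bar\partial$ appears in [SZ1, §2.2]. For $m=2$, the map $f$ is the wrinkling of a Lefschetz singularity studied by Lekili [Le].

## 2. The kernel and a corrected Cauchy–Riemann equation

Constants are independent of $N$, which is always large. The manifolds $(M,g_N)$ and bundles $L^N$ have uniformly bounded geometry, so Sobolev and interpolation inequalities hold with uniform constants. Balls of radius $R$ have volume at most $CR^{2m}$. The total volume is
$$V=N^m\operatorname{vol}_g(M)=\pi^mc_1(L)^mN^m/m!\,.$$

A *standard chart* at $x$ consists of normal coordinates $z\in\mathbb C^m$ in which $J_x$ is standard, together with a unitary trivialization of $L^N$ by radial parallel transport. Let $\Pi$ be the orthogonal projection onto $\mathcal H_N$. The covariance of $s$ is $\pi^m\Pi(x,y)$. We use two published estimates.

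**(K1)** [KMM, Theorem 1.2]. For all $k,l,A$,
$$|\nabla_x^k\nabla_y^l\Pi(x,y)|\le C_{k,l,A}(1+d(x,y))^{-A}.$$

**(K2)** [MM2, §1]. In a standard chart,
$$\pi^m\Pi(z,w)=e^{z\cdot\bar w-|z|^2/2-|w|^2/2}+O(t)$$
in every $C^k$ norm on bounded sets, uniformly in the centre.

The limit in (K2) is the covariance of $e^{-|z|^2/2}F(z)$, where $F=\sum c_\alpha z^\alpha/\sqrt{\alpha!}$. In particular $j^ks(x)$ has a uniformly bounded density.

Let $H(x)$ be the $(2,0)$-part of $\nabla^2s(x)$, viewed as a symmetric matrix. Uniformly in $x$, the covariance of $(s,\partial s,H)(x)$ tends to that of three independent variables: standard Gaussians in $\mathbb C$ and $\mathbb C^m$, and the Gaussian matrix of (1.4).

**Lemma 2.1.** *The covariance of $(s(x),\partial s(x),s(y),\partial s(y))$ has least eigenvalue at least $c\min(1,d(x,y))^6-Ct$.*

*Proof.* If $d=d(x,y)$ exceeds a large constant, this follows from (K1) and the one-point statement above. Otherwise (K2) reduces it to the same bound for the 1-jets of $F$ at $0$ and $(d,0,\dots,0)$.

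Any pair of 1-jets of norm at most one at these points is realized by a polynomial $p(z_1)+\sum_{j\ge2}z_jq_j(z_1)$ with $\deg p\le3$, $\deg q_j\le1$ and coefficients $O(d^{-3})$. So the map from $(c_\alpha)\in\ell^2$ to the pair of jets has a right inverse of norm $O(d^{-3})$. This gives the bound. ∎

Define the differential operator
$$Ds=\bar\partial s-t\,b,$$
where $b$ is given by (1.3) with $\nu=\nu(x)$ and $H=H(x)$.

**Lemma 2.2.** *For all $k,A$ we have $|\nabla_x^kD_x\Pi(x,y)|\le C_{k,A}\,t^{3/2}(1+d(x,y))^{-A}$.*

*Proof.* Let $s\in\mathcal H_N$ have $L^2$ norm one. By (K1) and Schur's test, all its Sobolev norms are bounded. In this proof, error terms for sections are measured in $L^2$, and $\delta>0$ is arbitrarily small.

Since $d\omega=0$, the Weitzenböck formula on sections reads $2\bar\partial^*\bar\partial=t^2\Delta_N$. Hence $\bar\partial^*\bar\partial s=O(t^2)$ and $\bar\partial s=O(t)$. By interpolation, all derivatives of $\bar\partial s$ are $O(t^{1-\delta})$. The curvature has type $(1,1)$, so
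$$(\bar\partial\bar\partial s)_{ij}=t\sum_k\nu_{ij}^k\nabla_ks .$$

Work in finitely many fixed local frames. The covariant derivatives of the fields $te_j$, and the derivatives of the coefficients $\nu_{ij}^k$, are $O(t)$. Thus $[\nabla_j,\nabla_k]$ and $[\nabla_j,\nabla_{\bar k}]-\delta_{jk}$ are first order operators with coefficients $O(t)$. It follows that $\nabla_jH_{lk}$ is totally symmetric up to $O(t)$, and that
$$\nabla_{\bar i}H_{lk}=-\delta_{il}\nabla_ks-\delta_{ik}\nabla_ls+O(t^{1-\delta}).$$
The first fact and the skew-symmetry of $\nu$ give $\bar\partial^*b=O(t)$. The second fact and (1.2) give, up to $O(t^{1-\delta})$,
$$(\bar\partial b)_{ij}=\nabla_{\bar i}b_j-\nabla_{\bar j}b_i=\frac13\sum_k\big(2\nu_{ij}^k-\nu_{jk}^i-\nu_{ki}^j\big)\nabla_ks=\sum_k\nu_{ij}^k\nabla_ks .$$
Therefore $\bar\partial Ds$ and $\bar\partial^*Ds$ are both $O(t^{2-\delta})$.

Every $L^N$-valued $(0,1)$-form $\phi$ satisfies
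$$\|\phi\|_{L^2}\le C\big(\|\bar\partial\phi\|_{L^2}+\|\bar\partial^*\phi\|_{L^2}\big).$$
This is [MM1, Theorem 2.5] after rescaling, since the spin$^c$ Dirac operator of $g$ differs from $\sqrt2(\bar\partial+\bar\partial^*)$ by an endomorphism independent of $N$. So $Ds=O(t^{2-\delta})$.

All Sobolev norms of $Ds$ are bounded. Interpolation and Sobolev embedding then give $\sup|\nabla^kDs|\le C_kt^{7/4}$. Apply this to $\Pi(\cdot,y)$, whose $L^2$ norm is bounded, and take a weighted geometric mean with (K1). ∎

Fix $k_0\ge2$, and put
$$\mathcal Js=\big((\nabla^ls)_{l\le k_0+2},\ (t^{-3/2}\nabla^lDs)_{l\le k_0}\big),\qquad\|s\|_U=\sup_U|\mathcal Js| .$$
Write $\operatorname{dist}_U$ for distance in this seminorm on $\mathcal H_N$. By (K1) and Lemma 2.2,
$$|\nabla^k_x\mathcal J_x\Pi(x,y)|\le C_{k,A}(1+d(x,y))^{-A}.\tag{2.1}$$
In particular $\|s\|_M\le C\|s\|_{L^2}$ on $\mathcal H_N$. The definition of $D$ gives
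$$|\nabla^l\bar\partial s|\le Ct\|s\|_U\quad\text{on }U\qquad(l\le k_0).\tag{2.2}$$

## 3. From local to global probabilities

Let $W$ be complex white noise with values in $L^N$. For a Borel set $S\subset M$, put
$$s_S=\pi^{m/2}\Pi(1_SW)\in\mathcal H_N .$$
We take $s=s_M$. The section $s_S$ is additive in $S$, and disjoint sets give independent sections. Let $U^1$ denote the open 1-neighbourhood of $U$.

We use the Sobolev inequality
$$\|s\|_U^2\le C\sum_{k\le m+1}\int_{U^1}|\nabla^k\mathcal Js|^2.\tag{3.1}$$
We also use the following bound for a Hilbert–Schmidt operator $T$, obtained by diagonalizing $T^*T$:
$$\mathbb E\,e^{\tau\|TW\|^2}\le e^{2\tau\|T\|_{HS}^2}\qquad\text{if }0\le\tau\|T\|^2\le\tfrac12.\tag{3.2}$$

**Lemma 3.1.** *Suppose that $U$ lies in a ball of radius $2K$, where $K\ge1$, and that $d(U,S)\ge R\ge0$. Then for every $A$,*
$$\mathbb P(\|s_S\|_U>v)\le CK^{2m}\exp\big(-c_Av^2(1+R)^A\big).$$

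*Proof.* Split $U$ into at most $CK^{2m}$ pieces of diameter at most one. For each piece, the right side of (3.1) for $s_S$ has the form $\|TW\|^2$. By (2.1), $\|T\|^2\le\|T\|_{HS}^2\le C_A(1+R)^{-A}$. Apply (3.2) and Markov's inequality. ∎

Let $K$ be large, with $10K$ less than the injectivity radius of $g_N$. Choose a maximal $K$-separated set $x_1,\dots,x_n$, so that $n\le CV/K^{2m}$. Partition $M$ into the cells
$$U_i=B(x_i,K)\setminus\bigcup_{j<i}B(x_j,K).$$
Let $U_i'$ and $U_i''$ be the sets of points at distance more than $\sqrt K$ and $\sqrt K+1$, respectively, from $M\setminus U_i$. The set $U_i^1\setminus U_i''$ lies within $\sqrt K+1$ of boundedly many spheres of radius $K$. Hence
$$(U_i'')^1\subset U_i',\qquad\operatorname{vol}(U_i^1\setminus U_i'')\le CK^{2m-1/2}.\tag{3.3}$$

**Proposition 3.2.** *Fix $\beta>0$, let $K\ge K_0(\beta)$, and put $u=K^{-\beta}$. Let $\mathcal B_1,\dots,\mathcal B_n\subset\mathcal H_N$ be Borel sets, and let $G$ be the event that $s$ lies in none of them.*

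*(a) If $q_i^+=\mathbb P(\operatorname{dist}_{U_i}(s,\mathcal B_i)<u)$ is at most $1/K$ for all $i$, then*
$$\mathbb P(G\text{ and }\|s\|_M\le K)\ge\exp\Big(-(1+2K^{-1/2})\sum_i q_i^+-uV\Big).$$

*(b) With $q_i^-=\mathbb P(\operatorname{dist}_{U_i'}(s,\mathcal H_N\setminus\mathcal B_i)\ge u)$, we have*
$$\mathbb P(G)\le\exp\Big(-(1-2/K)\sum_i q_i^-+uV\Big).$$

*The same statements hold, with the same proof, for $r$-tuples of independent sections.*

*Proof of (a).* We recall the local lemma [EL; AS, Lemma 5.1.1]. Let finitely many events $E_a$ be indexed by the vertices of a graph, each independent of the σ-algebra generated by the other events not adjacent to it. If $y_a\in[0,1)$ satisfy $\mathbb P(E_a)\le y_a\prod_{a'\sim a}(1-y_{a'})$, then with probability at least $\prod_a(1-y_a)$ none of the events occurs.

For $j\ge0$ let $B_{ij}=B(x_i,2^{j+1}K)$ and $s_{ij}=s_{B_{ij}}$. Define
$$E_{i0}=\{\operatorname{dist}_{U_i}(s_{i0},\mathcal B_i)<u/2\}\cup\{\|s_{i0}\|_{U_i}>K-1\},$$
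$$E_{ij}=\{\|s_{ij}-s_{i,j-1}\|_{U_i}>2^{-j-2}u\}\qquad(j\ge1).$$
Only finitely many of these events are nonempty, since $M$ is compact. If none occurs, then $\|s-s_{i0}\|_{U_i}\le u/4$ for all $i$. Hence $G$ holds and $\|s\|_M\le K$.

Lemma 3.1, with $A$ large in terms of $m$ and $\beta$, gives
$$\mathbb P(E_{i0})\le q_i^++e^{-K},\qquad\mathbb P(E_{ij})\le\exp(-2^{3mj}K)\quad(j\ge1).$$
The event $E_{ij}$ depends only on the noise in $B_{ij}$. Declare two events adjacent when their balls meet, and take
$$y_{i0}=(1+K^{-1/2})(q_i^++e^{-K}),\qquad y_{ij}=2^{-3mj}e^{-K}\quad(j\ge1).$$
For each $j'$, the ball $B_{ij}$ meets at most $C2^{2m(j+j')}$ of the balls $B_{i'j'}$. So the product of $1-y$ over the neighbours of $E_{ij}$ is at least $\exp(-C2^{2mj}/K)$. The hypothesis of the local lemma therefore follows from
$$(1+K^{-1/2})e^{-C/K}\ge1,\qquad 2^{3mj}K\ge K+3mj\log2+C2^{2mj}/K\quad(j\ge1).$$
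Both hold for large $K$. Finally,
$$-\sum_{i,j}\log(1-y_{ij})\le(1+2K^{-1/2})\sum_iq_i^++Cne^{-K},$$
and $Cne^{-K}\le uV$.

*Proof of (b).* Let $I_i$ be the indicator of the event $\operatorname{dist}_{U_i'}(s_{U_i},\mathcal H_N\setminus\mathcal B_i)\ge u/2$. These indicators are independent. By Lemma 3.1, $\mathbb EI_i\ge q_i^--e^{-K}$.

If $G$ holds and $I_i=1$, then $\|s-s_{U_i}\|_{U_i'}\ge u/2$. So on $G$, inequality (3.1) gives
$$\sum_iI_i\le Q:=Cu^{-2}\sum_i\sum_{k\le m+1}\int_{(U_i')^1}|\nabla^k\mathcal Js_{M\setminus U_i}|^2 .$$
The sets $(U_i')^1$ are disjoint. Thus $Q=\|TW\|^2$, where the kernel of $T$ is bounded by $C_Au^{-1}(1+d(x,y))^{-A}$ and vanishes for $d(x,y)<\sqrt K-1$. Schur's test and direct integration give, for every $A$,
$$\|T\|^2\le C_{A,\beta}K^{-A},\qquad\|T\|_{HS}^2\le C_{A,\beta}K^{-A}V.$$
By Hölder's inequality, (3.2) and independence,
$$\begin{aligned}\mathbb P(G)\le\mathbb E\,e^{K(Q-\sum I_i)}&\le\big(\mathbb E\,e^{K^2Q}\big)^{1/K}\big(\mathbb E\,e^{-K\sum I_i}\big)^{1-1/K}\\&\le\exp\Big(2K\|T\|_{HS}^2-(1-1/K)(1-e^{-K})\sum_i\mathbb EI_i\Big).\end{aligned}$$
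Taking $A$ large proves (b). ∎

**Proof of Theorem D.** Take $k_0=k+2$, $u=\eta$ and $K=\eta^{-\gamma}$, with $\gamma>0$ small. Let $\mathcal B_i$ be the set of tuples with $\operatorname{dist}(j^ks,\Sigma)<\eta$ somewhere in $U_i$.

Suppose that $\operatorname{dist}_{U_i}(s,\mathcal B_i)<u$ and $\|s\|_{U_i^1}\le K$. Then on a whole ball of radius $\eta$ in $U_i^1$ we have
$$|j^ks|\le CK,\qquad\operatorname{dist}(j^ks,\Sigma)\le CK\eta .$$
At any fixed point this has probability at most $K^C\eta^{2m+\delta}$, because the jet has bounded density and $\Sigma$ is a cone. Apply Markov's inequality to the volume of the set of such points. Together with Lemma 3.1, this gives
$$q_i^+\le K^{C'}\eta^\delta+e^{-K}\le\eta^{2\delta/3}\le1/K$$
when $\gamma$ and then $\eta$ are small enough. Proposition 3.2(a) and (2.2) finish the proof. ∎

## 4. Defects and their model

We treat four kinds of *defect* of a section at a point.

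- **(S)** $s=0$ and $|\partial s|\le|\bar\partial s|$.
- **(S′)** $s=0$ and $|\partial s|=|\bar\partial s|$.
- **(AC)** $s=0$, $\bar\partial s\ne0$, and $\partial s=\zeta\,\overline{\bar\partial s}$ for some $|\zeta|<1$.
- **(T)** $|s|\le\eta$ and $|\partial s|\le\eta$.

Here $m\ge2$ in (S) and (S′), and $m=2$ in (AC). Linear algebra gives
$$i\,\nabla s\wedge\overline{\nabla s}\wedge\omega^{m-1}=(\text{positive factor})\cdot\big(|\partial s|^2-|\bar\partial s|^2\big)\,\omega^m.\tag{4.1}$$
So $Z(s)$ is symplectic exactly when there is no defect (S′). The defects (AC) are the anticomplex points.

Let $\det H\ne0$, and let $b$ and $f$ be as in (1.3). Then $\partial f=Hz$ and $\bar\partial f=b$. Put
$$\kappa=\bar b^TH^{-1}\bar b,\qquad\psi(\zeta)=f(\zeta H^{-1}\bar b)=\tfrac12\kappa\zeta^2+\bar\kappa\bar\zeta .$$
The critical values of $f$ form the curve $\Gamma=\psi(\{|\zeta|=1\})$.

If $\kappa\ne0$, then $\psi$ is injective on the closed unit disc: $\psi(\zeta)=\psi(\zeta')$ with $\zeta\ne\zeta'$ would force $|\zeta+\zeta'|=2$. Its Jacobian is $|\kappa|^2(|\zeta|^2-1)$. So the image of the disc has area $\pi|\kappa|^2/2$.

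For each kind of defect, define a compact set $\Omega\subset\mathbb C$ and an open subset $\Omega^\circ$ as follows.

| Defect | $\Omega$ | $\Omega^\circ$ |
|---|---|---|
| (S), (S′) | $f(\{\lvert Hz\rvert\le\lvert b\rvert\})$ | $f(\{\lvert Hz\rvert<\lvert b\rvert\})\setminus\Gamma$ |
| (AC) | $\psi(\{\lvert\zeta\rvert\le1\})$ | $\Omega\setminus\Gamma$ |
| (T) | closed unit disc | open unit disc |

In each case $\Omega\setminus\Omega^\circ$ has area zero. In the first row this is clear if $b=0$. Otherwise $f$ is a submersion on $\{|Hz|<|b|\}$, and the image is an open semialgebraic set with closure $\Omega$.

A *mark* is a triple $(\nu,a,H)$, where $a\in\mathbb C$, $\det H\ne0$, and $\nu$ lies in a fixed large closed ball of tensors satisfying (1.2). For $0\le\theta\le1$ put
$$\mathcal F_\theta=\{\operatorname{dist}(-a,\Omega)\le\theta\},\qquad\mathcal O=\{-a\in\Omega^\circ\}.$$
The sets $\Omega$ and $\Gamma$ vary continuously in the Hausdorff metric. So $\mathcal F_\theta$ is closed in the space of marks, and the implicit function theorem shows that $\mathcal O$ is open. Choose open sets $\mathcal O_\theta$, with compact closure in $\mathcal O$, that increase to $\mathcal O$ as $\theta\downarrow0$. All these sets can be taken invariant under unitary changes of frame in $TM$ and $L^N$.

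For a Borel set $\mathcal E\subset\mathcal F_1$, define a function of $\nu$ by
$$\mu(\mathcal E)=\pi^{-m-1}\,\mathbb E\big[\,|\det H|^2\operatorname{area}\{a:(\nu,a,H)\in\mathcal E\}\big],$$
with $H$ Gaussian as in (1.4). The set $\Omega$ lies in the disc of radius $1+\frac32|b|^2\|H^{-1}\|$, and $|\det H|\,\|H^{-1}\|\le\|H\|^{m-1}$. Therefore
$$|\det H|^2\operatorname{area}\{a:(\nu,a,H)\in\mathcal F_1\}\le C(1+\|H\|)^{2m+2}.\tag{4.2}$$
Put $\lambda=\mu(\mathcal F_0)=\mu(\mathcal O)$.

**Lemma 4.1.** *The function $\lambda$ is continuous, and $\mu(\mathcal F_\theta\setminus\mathcal O_\theta)\to0$ uniformly as $\theta\to0$. Moreover:*

1. *In cases (S) and (S′), $\lambda=\Phi(\nu)\asymp|\nu|^4$. For $m=2$ it is a constant multiple of $|\nu|^4$.*
2. *In case (AC), $\lambda=\frac{25}{162\pi^2}|\nu|^4$.*
3. *In case (T), $\lambda=(m+1)!/\pi^m$.*

*Proof.* By (4.2) and Fatou's lemma, $\mu$ of a closed set is upper semicontinuous and $\mu$ of an open set is lower semicontinuous. So $\lambda$ is continuous. The upper semicontinuous functions $\mu(\mathcal F_\theta\setminus\mathcal O_\theta)$ decrease to zero, hence converge uniformly by Dini's theorem.

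(1) Replacing $b$ by $\tau b$, with $\tau>0$, multiplies $\Omega$ by $\tau^2$. So $\Phi$ is homogeneous of degree four.

If $b=0$ for every $H$, then $\nu_{jl}^k$ is skew in $l,k$. It is then totally skew, and (1.2) gives $\nu=0$. So for $\nu\ne0$ we have $b\ne0$ almost surely, and $\Omega$ has positive area. Thus $\Phi(\nu)>0$, and continuity gives $\Phi\asymp|\nu|^4$. For $m=2$, the group $U(2)$ acts transitively on $\{|\nu|=1\}$.

(2) By this transitivity we may take $\nu_{12}^1=-\nu_{21}^1=1$ and all other components zero. Then $|\nu|^4=4$, $b=\frac13(H_{12},-H_{11})$, and
$$9\kappa\det H=H_{22}\bar H_{12}^2+\bar H_{11}\big(2|H_{12}|^2+|H_{11}|^2\big).$$
The two terms are orthogonal, and the first has second moment $4$. Write $|H_{11}|^2=2X$ and $|H_{12}|^2=Y$, with $X,Y$ independent standard exponentials. The second term has second moment
$$8\,\mathbb E[X(X+Y)^2]=4\,\mathbb E(X+Y)^3=96 .$$
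Hence $\lambda=\pi^{-3}\cdot\frac\pi2\cdot\frac{100}{81}=\frac{25}{162\pi^2}|\nu|^4$.

(3) We need $d_m:=\mathbb E|\det H|^2=(m+1)!$. Clearly $d_1=2$. Expand $\det H=H_{11}\det H'-v^T\operatorname{adj}(H')v$, where $v$ is a standard Gaussian vector. This gives
$$d_m=2d_{m-1}+2\,\mathbb E\|\operatorname{adj}H'\|_{HS}^2 .$$
Euler's identity for $\det H'$ and Gaussian integration by parts give $2\,\mathbb E\|\operatorname{adj}H'\|_{HS}^2=(m-1)d_{m-1}$. So $d_m=(m+1)d_{m-1}$. ∎

## 5. The local estimate

Define the scales $\varepsilon$ and $h$ by
$$\varepsilon=t,\quad h=t^2\quad\text{in cases (S), (S′), (AC)};\qquad\varepsilon=h=\eta\quad\text{in case (T)}.$$
Under the hypotheses of Theorems A–C, we have $t\le\varepsilon^\alpha$ for a fixed $\alpha\in(0,1]$. Put
$$K=\varepsilon^{-\gamma},\qquad u=\varepsilon^5 .$$
All limits are taken as $\varepsilon\to0$.

We write $O^*(X)$ for a quantity bounded by $K^CX$ for small $\varepsilon$, where the exponent $C$ depends only on $m$. Only finitely many such exponents occur. We fix $\gamma>0$ so small, in terms of $m$ and $\alpha$, that every term $O^*(\varepsilon^{\alpha/4})$ below tends to zero.

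Let $\mathcal D(U)\subset\mathcal H_N$ be the set of sections with a defect in $U$. Define the events
$$\mathrm{May}(U)=\{\operatorname{dist}_U(s,\mathcal D(U))<u\},\qquad\mathrm{Must}(U)=\{\operatorname{dist}_U(s,\mathcal H_N\setminus\mathcal D(U))\ge u\}.$$
The first says that some small perturbation of $s$ has a defect in $U$. The second says that every small perturbation has one.

**Proposition 5.1.** *Uniformly over σ-compact sets $U$ contained in a ball $B(x_0,K)$,*
$$\mathbb P(\mathrm{May}(U))\le h^2\int_{U^1}\lambda\,dV+o(h^2K^{2m}),$$
$$\mathbb P(\mathrm{Must}(U^1))\ge h^2\int_U\lambda\,dV-o(h^2K^{2m}).$$

*Proof.* Let $\mathcal T$ be the event $\|s\|_{B(x_0,2K)}\le K$. By Lemma 3.1, its complement has probability smaller than any power of $\varepsilon$.

**Step 1: exceptional events.** Call a point *nearly singular* if $|s|\le Kh$ and $|\partial s|\le K^2\varepsilon$ there. Put $\rho=K^{-m(4m+4)}$. We claim that
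$$\mathbb P\big(\mathcal T\text{, and some nearly singular point of }U^1\text{ has }|\det H|\le\rho\big)=o(h^2),\tag{5.1}$$
$$\mathbb P\big(\mathcal T\text{, and }U^1\text{ has two nearly singular points at distance}\ge K^{-3}\big)=O^*(h^4).\tag{5.2}$$

On $\mathcal T$, every point within $\varepsilon$ of a nearly singular point satisfies
$$|s|\le K^3h,\qquad|\partial s|\le K^3\varepsilon.\tag{5.3}$$
When $h=t^2$, this uses (2.2). On the event in (5.1), we also have $|\det H|\le2\rho$ on this $\varepsilon$-ball.

The density of $(s,\partial s,H)(y)$ is at most $Ce^{-c|\cdot|^2}$. For a symmetric matrix with independent Gaussian entries on and above the diagonal, the ratio of two successive leading principal minors is a diagonal entry plus a function of the other entries. Each of these $m$ ratios therefore has bounded density. Their product is $\det H$, so $\{|\det H|\le2\rho\}$ has Gaussian measure $O(\rho^{2/m})$.

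Thus at a fixed point, (5.3) and $|\det H|\le2\rho$ hold together with probability at most $CK^{6m+6}h^2\varepsilon^{2m}\rho^{2/m}$. Apply Markov's inequality to the volume of the set of such points in $B(x_0,2K)$. The probability in (5.1) is then at most $CK^{8m+6}\rho^{2/m}h^2=CK^{-2}h^2$.

For (5.2), use the same argument on pairs of points. By Lemma 2.1, the joint density of $(s,\partial s)$ at two points at distance at least $K^{-3}/2$ is $O^*(1)$. So (5.3) holds at both with probability $O^*(h^4\varepsilon^{4m})$. On the event in (5.2), the set of such pairs has volume at least $c\varepsilon^{4m}$. This proves (5.2).

**Step 2: counting zeros of $\partial s$.** A *marked point* is a point $x$ with $\partial s(x)=0$ and $|\det H(x)|\ge\rho/2$. Its mark is $(\nu(x),s(x)/h,H(x))$. For an invariant Borel set $\mathcal E\subset\mathcal F_1$, let $X(U,\mathcal E)$ be $1_{\mathcal T}$ times the number of marked points in $U$ with mark in $\mathcal E$. We claim that
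$$\mathbb EX(U,\mathcal E)=h^2\int_U\mu(\mathcal E)\,dV+o(h^2K^{2m}),\tag{5.4}$$
and likewise with $U^1$ in place of $U$.

On $\mathcal T$, inequality (2.2) and the curvature identity show that all components of $\nabla^2s$ other than $H$ are $O(Kt+|s|)$. Hence
$$\nabla(\partial s)=H+O(Kt+|s|),\qquad|\nabla^2(\partial s)|\le CK.\tag{5.5}$$
At a point counted by $X(U,\mathcal E)$, both $\|H^{-1}\|$ and $|a|$ are $O^*(1)$. So the real Jacobian of $\partial s$ there is $(1+o(1))|\det H|^2$.

Let $p_x$ be the density of $\xi=(s,\partial s,H)(x)$. We apply the weighted Kac–Rice formula [AW, Chapter 6]. Since $\mathcal H_N$ is finite dimensional, it holds for all nonnegative Borel weights, by the coarea formula. It gives
$$\mathbb EX(U,\mathcal E)=(1+o(1))\,h^2\int_U\iint|\det H|^2\,p_x(ha,0,H)\,\mathbb P\big(\mathcal T\mid\xi=(ha,0,H)\big)\,da\,dH\,dV(x).$$
The inner integral is over marks in $\mathcal E$ with $|\det H|\ge\rho/2$.

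On compact sets of marks, $p_x(ha,0,H)$ converges uniformly to $\pi^{-m-1}$ times the Gaussian density of $H$.

On such sets the conditional probability also tends uniformly to one. To see this, write $s=s^\perp+R\xi$, where $R\xi$ is the section of least $L^2$ norm with jet $\xi$. Then $s^\perp$ is independent of $\xi$, and $\|R\xi\|_M\le C|\xi|$. By Lemma 3.1, $\|s^\perp\|_{B(x_0,2K)}\le K/2$ with probability tending to one.

Finally, (4.2) and the Gaussian bound on $p_x$ show that marks with $\|H\|$ large or $|\det H|$ small contribute uniformly little. This proves (5.4).

**Step 3: approximation by the model.** Consider the cases with $h=t^2$. Suppose that $\mathcal T$ holds and that $x\in U^1$ is a marked point with $|a|=O^*(1)$. The bound on $Ds$ contained in $\mathcal T$ gives $\bar\partial s(x)=tb+O(Kt^{3/2})$. In a standard chart at $x$, Taylor's formula and the bounds on $\nabla^2s$ in Step 2 give
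$$\begin{aligned}t^{-2}s(tz)&=a+f(z)+O^*(t^{1/2}),\\ t^{-1}(\partial s)(tz)&=Hz+O^*(t^{1/2}),\\ t^{-1}(\bar\partial s)(tz)&=b+O^*(t^{1/2}).\end{aligned}\tag{5.6}$$
These hold in $C^1$ for $|z|=O^*(1)$, and the first also holds in $C^2$. Since $u=t^5$, they remain true for any $s'$ with $\|s'-s\|_{B(x,1)}<u$.

**Step 4: the upper bound.** Suppose that $\mathcal T$ and $\mathrm{May}(U)$ hold. Let $y\in U$ be a defect of a section $s'$ with $\|s'-s\|_U<u$. By (2.2), $y$ is nearly singular for $s$. By (5.1) we may assume $|\det H(y)|>\rho$, so that $\|H(y)^{-1}\|=O^*(1)$.

By (5.5) and the inverse function theorem, $\partial s$ has a zero $x$ with $d(x,y)=O^*(\varepsilon)$. It is a marked point. On the segment from $y$ to $x$ we have $|\nabla s|=O^*(\varepsilon+t)$, so
$$|s(x)|\le|s(y)|+O^*\big(\varepsilon(\varepsilon+t)\big).$$

In case (T), this gives $|a|\le1+o(1)$.

In the other cases it gives $|a|=O^*(1)$. Write $y=tz$ in the chart at $x$. By (5.6),
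$$a+f(z)=O^*(t^{1/2}),\qquad|Hz|\le|b|+O^*(t^{1/2}).$$
In case (AC) we also have $Hz=\zeta\bar b+O^*(t^{1/2})$ with $|\zeta|<1$. Moving $z$ by $O^*(t^{1/2})$ removes the error in the condition on $Hz$. Hence $\operatorname{dist}(-a,\Omega)=O^*(t^{1/2})$.

So in every case, for fixed $\theta>0$ and small $\varepsilon$, we have $X(U^1,\mathcal F_\theta)\ge1$. Apply (5.4), then let $\theta\to0$ using Lemma 4.1. This proves the upper bound.

**Step 5: the lower bound.** Fix $\theta>0$. Suppose that $\mathcal T$ holds and that $x\in U$ is a marked point with mark in $\mathcal O_\theta$. We show that $\mathrm{Must}(U^1)$ holds for small $\varepsilon$. Let $\|s'-s\|_{U^1}<u$. The arguments below are uniform in the mark, because $\mathcal O_\theta$ has compact closure in $\mathcal O$.

In case (T), the point $x$ itself is a defect of $s'$.

In case (AC), consider the system
$$a+f(z)=0,\qquad Hz=\zeta\bar b,\qquad|\zeta|\le1.\tag{5.7}$$
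By the properties of $\psi$, it has exactly one solution. This solution is nondegenerate and has $|\zeta|<1$. By (5.6) and the inverse function theorem, $s'$ has exactly one anticomplex point in the range of (5.6).

In cases (S) and (S′), the number $-a$ is a regular value of $f$. Some component $Y$ of $f^{-1}(-a)$ meets $\{|Hz|<|b|\}$. Suppose that $Y$ were contained in $\{|Hz|\le|b|\}$. Then $Y$ would be compact, and (4.1) would give $\int_Y\omega_0^{m-1}<0$ for the standard form $\omega_0$ on $\mathbb C^m$. Since $m\ge2$, this contradicts Stokes' theorem.

So $Y$ contains a path from $\{|Hz|<|b|\}$ to $\{|Hz|>|b|\}$. By (5.6) and the implicit function theorem, $Z(s')$ contains a nearby path along which $|\partial s'|-|\bar\partial s'|$ changes sign. This gives a defect (S′), which is also a defect (S).

We have shown that $\mathbb P(\mathrm{Must}(U^1))\ge\mathbb P(X\ge1)$, where $X=X(U,\mathcal O_\theta)$. Each point $x$ counted by $X$ is nearly singular. By (5.5) it satisfies
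$$|\partial s(y)|\ge c_\theta\,d(x,y)\qquad\text{for }d(x,y)\le K^{-2}.\tag{5.8}$$
So these points are $K^{-2}$-separated, and $X=O^*(1)$. By (5.2),
$$\mathbb P(X\ge1)\ge\mathbb EX-\mathbb E[X1_{X\ge2}]=\mathbb EX-O^*(h^4).$$
Apply (5.4), then let $\theta\to0$. ∎

## 6. Proofs of Theorems A, B and C

Use the cells of Section 3, with $K$ and $u$ as in Section 5. Since $(U_i'')^1\subset U_i'$, we have
$$\mathrm{Must}((U_i'')^1)\subset\mathrm{Must}(U_i')\subset\mathrm{May}(U_i')\cap\mathrm{May}(U_i).$$
By Proposition 5.1 and (3.3), each of the events $\mathrm{Must}(U_i')$, $\mathrm{May}(U_i')$ and $\mathrm{May}(U_i)$ therefore has probability
$$h^2\int_{U_i}\lambda\,dV+o(h^2K^{2m}),\tag{6.1}$$
uniformly in $i$. This is at most $1/K$.

**Proof of Theorems A and C.** Apply Proposition 3.2(a) with $\mathcal B_i=\mathcal D(U_i)$, and Proposition 3.2(b) with $\mathcal B_i=\mathcal D(U_i')$. We have $n\le CV/K^{2m}$ and $u=o(h^2)$. So (6.1) gives
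$$\log\mathbb P(s\text{ has no defect})=-h^2\Big(\int_M\lambda\,dV+o(V)\Big).$$

In cases (S) and (S′), $h^2\,dV=N^{m-2}\,dV_g$. Theorem A follows from Lemma 4.1(1).

In case (T), $h=\eta$, and Lemma 4.1(3) gives $\lambda V=(m+1)c_1(L)^mN^m$. This proves Theorem C. ∎

**Proof of Theorem B.** We are in case (AC) with $m=2$, so $h^2\,dV=dV_g$. Events of probability $o(h^2K^4)$ in each cell have total probability $o(1)$. We call such events negligible.

Let $Y_i$ be the number of anticomplex points in $U_i$. We first show that, outside a negligible event, $Y_i\le1$ and any such point has index $-1$.

By Step 4, outside a negligible event, an anticomplex point $y\in U_i$ lies within $O^*(t)$ of a marked point $x$ with mark in $\mathcal F_\theta$. By (5.4), the probability that some marked point of $U_i^1$ has its mark in $\mathcal F_\theta\setminus\mathcal O_\theta$ is at most
$$h^2K^4\big(C\sup\mu(\mathcal F_\theta\setminus\mathcal O_\theta)+o(1)\big).$$
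By Lemma 4.1 the supremum tends to zero with $\theta$. We may therefore assume that the mark of $x$ lies in $\mathcal O_\theta$.

By (5.2), we may also assume that every other anticomplex point of $U_i$ is within $K^{-3}$ of $y$. By (5.8) and (2.2), such a point is within $K^2t$ of $x$. The uniqueness in Step 5 now gives $Y_i=1$.

The index of an isolated complex point of a graph $w_2=\varphi(w_1)$ in $\mathbb C^2$ is the winding number of $\partial\varphi/\partial\bar w_1$. We compute it at the solution $(z_0,\zeta)$ of (5.7). The tangent line there is spanned by $v=(\bar b_2,-\bar b_1)$, and $v^THv=\kappa\det H\ne0$. Take complex affine coordinates centred at $z_0$, with $w_2=\bar b^T(z-z_0)$ and $\partial/\partial w_1=v$. The level set has equation
$$\zeta w_2+\bar w_2+\tfrac12(\kappa\det H)\,w_1^2+O(|w_2||w|)=0 .$$
Since $|\zeta|<1$, it is a graph $w_2=c_1\bar w_1^2+c_2w_1^2+O(|w_1|^3)$ with $c_1\ne0$. So the complex point is nondegenerate, of index $-1$. By (5.6), the same holds for $y$.

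Next, let $I_i$ be the indicator that $s_{U_i}$ has an anticomplex point in $U_i'$. These indicators are independent. Outside a negligible event we have $\|s-s_{U_i}\|_{U_i'}<u$, by Lemma 3.1, and then
$$\mathrm{Must}(U_i')\subset\{I_i=1\}\subset\mathrm{May}(U_i'),\qquad\mathrm{Must}(U_i')\subset\{Y_i\ge1\}\subset\mathrm{May}(U_i).$$
By (6.1), with probability tending to one we have $Y_i=I_i$ for all $i$. Also
$$\max_i\mathbb EI_i\to0,\qquad\sum_i\Big|\mathbb EI_i-\int_{U_i}\lambda\,dV_g\Big|\to0 .$$
The $g$-diameters of the cells tend to zero. The Poisson limit theorem for independent indicators now gives convergence to the Poisson process with intensity $\lambda\,dV_g$. Lemma 4.1(2) identifies $\lambda$.

Finally we use Lai's formula [La]; see also [F]. Let $Z$ be a closed oriented surface embedded in an almost complex four-manifold, with isolated anticomplex points. Then the sum of their indices is
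$$\tfrac12\big(\chi(Z)+Z\cdot Z-c_1(M)\cdot Z\big).$$
For $Z=Z(s)$ this sum is $-X_N$, and $[Z]$ is Poincaré dual to $Nc_1(L)$. This gives the formula for $\chi(Z(s))$. ∎

**Remark 6.1 (other spaces of sections).** Theorems A and B use Lemma 2.2, which we proved for the Guillemin–Uribe spaces. Theorems C and D hold for every family of spaces satisfying (K1) and (K2), with $N^{-1/8}$ in place of $N^{-1/2}$ in Theorem D. These are the estimates supplied by the parametrix of [SZ1] for the spaces $H_J^0(M,L^N)$.

Indeed, (K2) shows that $\nabla^k\bar\partial s$ has variance $O(t)$. Cauchy–Schwarz and a geometric mean with (K1) give
$$|\nabla_x^k\bar\partial_x\Pi(x,y)|\le C_{k,A}\,t^{1/4}(1+d(x,y))^{-A}.$$
Replace $t^{-3/2}D$ by $t^{-1/4}\bar\partial$ in the definition of $\mathcal J$. Section 3 and case (T) of Section 5 then go through with $t^{1/4}$ in place of $t$ in the bounds on $\bar\partial s$.

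## References

[AS] N. Alon and J. Spencer, *The Probabilistic Method*, 4th ed., Wiley, 2016.

[A1] D. Auroux, Asymptotically holomorphic families of symplectic submanifolds, *Geom. Funct. Anal.* 7 (1997).

[A2] D. Auroux, Estimated transversality in symplectic geometry and projective maps, arXiv:math/0010052.

[A3] D. Auroux, A remark about Donaldson's construction of symplectic submanifolds, *J. Symplectic Geom.* 1 (2002).

[AW] J.-M. Azaïs and M. Wschebor, *Level Sets and Extrema of Random Processes and Fields*, Wiley, 2009.

[D1] S. K. Donaldson, Symplectic submanifolds and almost-complex geometry, *J. Differential Geom.* 44 (1996).

[D2] S. K. Donaldson, Lefschetz pencils on symplectic manifolds, *J. Differential Geom.* 53 (1999).

[EL] P. Erdős and L. Lovász, Problems and results on 3-chromatic hypergraphs and some related questions, in *Infinite and Finite Sets*, North-Holland, 1975.

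[F] F. Forstnerič, Stein domains in complex surfaces, *J. Geom. Anal.* 13 (2003).

[G] D. Gayet, Systoles and Lagrangians of random complex algebraic hypersurfaces, arXiv:1909.09023.

[GU] V. Guillemin and A. Uribe, The Laplace operator on the $n$-th tensor power of a line bundle: eigenvalues which are uniformly bounded in $n$, *Asymptotic Anal.* 1 (1988).

[KMM] Y. Kordyukov, X. Ma and G. Marinescu, Generalized Bergman kernels on symplectic manifolds of bounded geometry, *Comm. Partial Differential Equations* 44 (2019).

[La] H.-F. Lai, Characteristic classes of real manifolds immersed in complex manifolds, *Trans. Amer. Math. Soc.* 172 (1972).

[Le] Y. Lekili, Wrinkled fibrations on near-symplectic manifolds, *Geom. Topol.* 13 (2009).

[MM1] X. Ma and G. Marinescu, The spin$^c$ Dirac operator on high tensor powers of a line bundle, *Math. Z.* 240 (2002).

[MM2] X. Ma and G. Marinescu, Generalized Bergman kernels on symplectic manifolds, *Adv. Math.* 217 (2008).

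[Mo] J.-P. Mohsen, Limit holomorphic sections and Donaldson's construction of symplectic submanifolds, arXiv:1610.06111.

[MV] S. Muirhead and H. Vanneuville, The sharp phase transition for level set percolation of smooth planar Gaussian fields, *Ann. Inst. Henri Poincaré Probab. Stat.* 56 (2020).

[NS] F. Nazarov and M. Sodin, Asymptotic laws for the spatial distribution and the number of connected components of zero sets of Gaussian random functions, *J. Math. Phys. Anal. Geom.* 12 (2016).

[SZ1] B. Shiffman and S. Zelditch, Asymptotics of almost holomorphic sections of ample line bundles on symplectic manifolds, *J. Reine Angew. Math.* 544 (2002).

[SZ2] B. Shiffman and S. Zelditch, Asymptotics of almost holomorphic sections of ample line bundles on symplectic manifolds: an addendum, *Proc. Amer. Math. Soc.* 131 (2003), 291–302.
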